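\documentclass[a4paper, 11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=21mm]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The number of $k$-factors of a random regular graph\\ of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Z_k$ count the $k$-factors of a uniformly random $d$-regular graph on $n$ vertices, and let $X_3$ count its triangles. For all $3\le d\le n-1$ and $1\le k\le d-1$, with no restriction on how $d$ and $k$ depend on $n$, we prove that
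\[
\E\Bigl(\frac{Z_k}{\E Z_k}-1+\frac{X_3-\E X_3}{d^3}\Bigr)^2=O\Bigl(\frac{\min\{d,n-1-d\}^3}{d^7}\Bigr).
\]
From this we obtain the mean, variance and limit distribution of $Z_k$ whenever $d\to\infty$, completing the picture that Adler and Haber gave for fixed $d$. In particular, $Z_k$ is asymptotically normal if $\min\{d,n-d\}\to\infty$, as Gao conjectured. The sprinkling and enumeration conjectures of Isaev, McKay, Southwell and Zhukovskii also follow. The proof combines a Poincar\'e inequality for switchings with an expansion, to any order, of the edge probabilities of a random $k$-factor of an expander.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $3\le d\le n-1$ and $1\le k\le d-1$ be integers with $dn$ and $kn$ even. Both $d$ and $k$ may depend on $n$. Choose $G\sim G(n,d)$ uniformly among the simple $d$-regular graphs on $[n]$. We denote by $Z_k=Z_k(G)$ the number of its \emph{$k$-factors}, that is, its spanning $k$-regular subgraphs, and by $X_3=X_3(G)$ the number of its triangles. Put
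\begin{equation}\label{eq:defs}
Y_k=\frac{Z_k}{\E Z_k},\qquad D=\min\{d,\,n-1-d\},\qquad \sigma^2=\frac{(D-1)^3(1-D/n)^3}{6d^6}.
\end{equation}
If $D\le1$, all $d$-regular graphs on $[n]$ are isomorphic and $Z_k$ is constant. In every other case with $d\to\infty$, we show that the triangle count accounts for the fluctuations of $Z_k$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all large $n$ and all $d,k$ as above,
\begin{equation}\label{eq:main}
\E\Bigl(Y_k-1+\frac{X_3-\E X_3}{d^3}\Bigr)^2\le\frac{CD^3}{d^7}.
\end{equation}
If $d=d(n)\to\infty$, then the following hold for every choice of $k=k(n)$.
\begin{enumerate}
\item[\textup{(i)}] \textup{(mean)}
\begin{equation}\label{eq:mean}
\E Z_k\sim\sqrt2\,e^{1/4}\Bigl(\binom dk k^{k/2}(d-k)^{(d-k)/2}d^{-d/2}\Bigr)^n .
\end{equation}
\item[\textup{(ii)}] \textup{(second moment)} If $D\ge2$, then $\Var Y_k\sim\sigma^2$. For $D\to\infty$ this reads
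\[
\frac{\E Z_k^2}{(\E Z_k)^2}-1\sim\frac{(1-d/n)^3}{6d^3}.
\]
\item[\textup{(iii)}] \textup{(limit distribution)} If $D\to\infty$, then
\[
\frac{Z_k-\E Z_k}{\sqrt{\Var Z_k}}\Longrightarrow N(0,1).
\]
If $D\ge2$ is constant, then $d^3(Y_k-1)\Rightarrow\xi-\E\xi$, where $\xi\sim\mathrm{Poisson}((D-1)^3/6)$.
\item[\textup{(iv)}] \textup{(linkage)} If $D\ge2$, $1\le\ell\le d-1$ and $\ell n$ is even, then $\E(Y_k-Y_\ell)^2=O(\sigma^2/d)$. Thus the normalised counts agree on the scale of their own fluctuations.
\end{enumerate}
\end{theorem}

For $d\to\infty$ with $d\le n^{1/100}$, the left side of~\eqref{eq:main} is asymptotic to $1/(8d^4)$ (Lemma~\ref{lem:small}), so the bound has the right order there.

\begin{corollary}\label{cor:sprinkle}
Let $d_1,d_2\ge1$ with $d_1n,d_2n$ even and $3\le d=d_1+d_2\le n-1$. Let $(G_1,G_2)$ be a uniformly random pair of edge-disjoint regular graphs on $[n]$ with degrees $d_1,d_2$. The total variation distance between $G_1\cup G_2$ and $G(n,d)$ is $O(d^{-3/2})$, and it is asymptotic to $\sigma/\sqrt{2\pi}$ if $D\to\infty$. If $d\to\infty$ and $n-d_1\to\infty$, then $G(n,d_1)$ and $G(n,d)$ can be coupled so that the first is contained in the second with probability $1-o(1)$.
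\end{corollary}

\paragraph{Previous work.}
For fixed $d$ and $k$, Adler and Haber~\cite{AH} found the second moment and the limit law of $Y_k$, proved~\eqref{eq:mean}, and showed that $Y_k-Y_\ell\to0$ in probability. The cases $k=1,2$ go back to Bollob\'as and McKay~\cite{BM}, Janson~\cite{Janson95} and Robalewska~\cite{Rob}. Theorem~\ref{thm:main} and~\cite{AH} together give the limit law in every regime.

For growing $d$, the only limit theorem we know is that of Gao~\cite{GaoPM}, who proved that $Z_1$ is asymptotically normal when $d\to\infty$ and $d=O(n^{1/7}/\log n)$. She conjectured normality of $Z_k$ for every $k$ whenever $\min\{d,n-d\}\to\infty$ \cite[Conjecture~2]{GaoPM}. Part~(iii) proves this and shows that the condition $n-d\to\infty$ cannot be dropped.

Isaev, McKay, Southwell and Zhukovskii~\cite{IMSZ} conjectured that the distance in Corollary~\ref{cor:sprinkle} tends to $0$ whenever $d\to\infty$. This is their Conjecture~1.2, and it implies their Conjecture~1.1. They proved it in three cases: $d_1=1$ with $d=o(n^{1/3})$; $\min\{d_1,d_2,n-d\}\gg n/\log n$; and $d_1^2(n/\min\{d_2,n-d_2\})^{2d_1}\le\frac13\log n$. Hollom et al.~\cite{HLMPW} made further progress for $d=O(n^{1/10})$. Formula~\eqref{eq:mean} is Conjecture~1.6 of~\cite{IMSZ} and the three-part case of a conjecture of Hasheminezhad and McKay~\cite{HM}. It was known in several sparse ranges~\cite{HM} and for $k,d-k\gg n/\log n$ \cite[Theorem~1.7]{IMSZ}; we use the latter result. The last assertion of Corollary~\ref{cor:sprinkle} is the nesting conjecture of Gao, Isaev and McKay~\cite{GIM} when $d$ and $n-d_1$ grow. See~\cite{HLMPW} for the cases known before.

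\paragraph{Contribution.}
The idea of approximating the count by a linear function of $X_3$ is due to Gao~\cite{GaoPM}, following Janson~\cite{Janson94}. For $d\le n^{1/100}$ we justify it by making the second-moment calculation of~\cite{AH} uniform in $d$ and $k$. For larger $d$ we do not compute the second moment directly. We determine how $Z_k$ responds to a single switching and apply a Poincar\'e inequality.

That inequality (Lemma~\ref{lem:poincare}) has the order $nD$ for all degrees, up to an exponentially small error term. Estimates of this order were known for sparse bipartite graphs~\cite{TYswitch} and for $d=O(n^{1/7})$~\cite{Robertson}. Our proof starts from the discrete Bochner identity of Boudou et al.~\cite{BCDP}; Fu, Qin and Wang~\cite{FQW} also work with the square of a generator for switch dynamics. The inequality yields a central limit theorem for $X_3$ in the range left between the results of Gao~\cite{GaoT} and of Sah and Sawhney~\cite{SS}.

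The response to a switching comes from Lemma~\ref{lem:expansion}, which expands the edge probabilities of a random $k$-factor by flipping long alternating trails. Alternating paths were used to compare counts of matchings in expanders in~\cite{ENO,GJ}, and switching identities were iterated to a fixed point by Liebenau and Wormald~\cite{LW}. Isaev and McKay~\cite{IM} obtained expansions to any order by Fourier inversion, for host graphs of linear degree and factors of polynomial degree. We need sparse hosts and all $k\ge1$. We never evaluate the coefficients of our expansion. They do not depend on $n$, so the one that matters can be read off from the range $d\le n^{1/100}$.

\paragraph{Organisation.}
The Poincar\'e inequality is in Section~\ref{sec:switch} and the limit theorem for triangles is in Section~\ref{sec:triangles}. We prove~\eqref{eq:main} in Section~\ref{sec:second} and deduce the remaining statements in Section~\ref{sec:proof}.

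\section{Switchings and a Poincar\'e inequality}\label{sec:switch}

We always take $n$ large, and write $a\lesssim b$ for $a=O(b)$. Implied constants never depend on $n,d,k$. Let $A$ be the adjacency matrix of $G$, let $J$ be the all-ones matrix, and set
\[
p=\frac d{n-1},\qquad q=1-p,\qquad \bar A=J-I-A,\qquad W=A-p(J-I).
\]
The matrix $W$ has zero diagonal and zero row sums. We write $\|\cdot\|$ for the operator norm of a matrix.

We use two known facts. First, uniformly for $1\le d\le n-2$, the number of $d$-regular graphs on $[n]$ is
\begin{equation}\label{eq:RG}
(1+o(1))\sqrt2\,e^{1/4}(p^pq^q)^{\binom n2}\binom{n-1}d^n
\end{equation}
\cite{MW1,MW2,LW}. Hence every event satisfies
\begin{equation}\label{eq:transfer}
\Prob_{G(n,d)}(\cdot)\le e^{O(n\log n)}\,\Prob_{G(n,p)}(\cdot).
\end{equation}
Second, by \cite[Theorem~1.1]{CGJ}, \cite[Theorem~A]{TY} and complementation, there is an absolute constant $C_0$ with
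\begin{equation}\label{eq:spectral}
\Prob\bigl(\|W\|>C_0\sqrt D\bigr)\le n^{-100}.
\end{equation}

A \emph{switching} of $G$ is a $4$-cycle $\gamma$ of $K_n$ whose pairs are alternately edges and non-edges of $G$. It has four \emph{labellings} $v=(v_1,v_2,v_3,v_4)$ with $v_1v_2,v_3v_4\in G$ and $v_2v_3,v_4v_1\notin G$. Exchanging its edges and non-edges gives a $d$-regular graph $G^\gamma$, also written $G^v$. For a function $f$ of $G$, define
\[
\nabla_\gamma f=f(G^\gamma)-f(G),\qquad Lf=\sum_\gamma\nabla_\gamma f,\qquad \cE(f)=\E\sum_\gamma(\nabla_\gamma f)^2=-2\,\E[fLf].
\]
Switchings connect all $d$-regular graphs on $[n]$. For $d\ge3$, Cooper, Dyer and Greenhill~\cite{CDG} proved that $\Var f\le n^{O(1)}\cE(f)$.

\begin{lemma}[Poincar\'e inequality]\label{lem:poincare}
There are absolute constants $C,c>0$ such that, for $D\ge1$ and every $f$,
\[
\Var f\le\frac{C}{nD}\,\cE(f)+e^{-cn^2}\|f\|_\infty^2 .
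\]
\end{lemma}

\begin{proof}
Complementation preserves switchings, so assume $d=D$. Put $u(\gamma)=\nabla_\gamma f$, $|u|^2=\sum_\gamma u(\gamma)^2$, and $s_e=\sum_{\gamma\ni e}u(\gamma)$ for each pair $e$. Let $\cH=\E\sum(\nabla_\gamma\nabla_\delta f)^2$, summed over ordered pairs of switchings of $G$ that have no pair in common.

\emph{The Bochner identity.}
If $\gamma,\delta$ have no pair in common, they commute, and the sum of $u(\gamma)u(\delta)$ over the four graphs $G,G^\gamma,G^\delta,G^{\gamma\delta}$ is $(\nabla_\gamma\nabla_\delta f)^2$. Such terms therefore contribute $\cH/4$ to $\E(Lf)^2$. The other terms of $(Lf)^2$ agree with $\sum_es_e^2$, except when $\gamma,\delta$ share at least two pairs. Each $\gamma$ has $O(d)$ such partners, so
\begin{equation}\label{eq:bochner}
\tfrac14\cH+\E\sum_es_e^2\le\E(Lf)^2+O(d)\,\cE(f).
\end{equation}

\emph{Cubes.}
A \emph{cube} is a triple $(G,v,w)$ in which $v,w$ are labelled switchings of $G$ on eight distinct vertices and $v_iw_i\notin G$ for all $i$. Its side faces $\phi=(v_1,v_2,w_2,w_1)$ and $\phi'=(v_3,v_4,w_4,w_3)$ are also switchings of $G$. Put $g=f(G^{vw})-f(G)$ and $g'=f(G^{\phi\phi'})-f(G)$. The map
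\[
(G,v,w)\mapsto\bigl(G^{vw},(v_2,v_3,v_4,v_1),(w_2,w_3,w_4,w_1)\bigr)
\]
permutes the cubes. Switching the side faces of the new cube again produces $G^{\phi\phi'}$, so the map sends $(g,g')$ to $(-g,g'-g)$. Summing over all cubes, we get $\sum g^2=2\sum gg'$.

Up to second differences, $g=u(v)+u(w)$ and $g'=u(\phi)+u(\phi')$. The cubes of a fixed $G$ are permuted by exchanging $v$ with $w$, and by shifting all indices by $2$. Each switching occurs as $v$, $w$, $\phi$ or $\phi'$ in $O(n^2d^2)$ of them, and each of the pairs $(v,w)$ and $(\phi,\phi')$ determines the cube. Cauchy--Schwarz now gives
\begin{equation}\label{eq:cube}
\E\sum_{v,w}\bigl(u(v)^2+u(v)u(w)-4u(v)u(\phi)\bigr)=O\bigl(nd\sqrt{\cE(f)\cH}+\cH\bigr),
\end{equation}
where the sum is over the cubes of $G$.

\emph{The three sums.}
Fix a small constant $\varepsilon>0$. Suppose that $d\le\varepsilon n$ or $\|W\|\le\varepsilon^3n$. We claim that, with constants independent of $\varepsilon$,
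\begin{align*}
\sum u(v)^2&\ge c\,n^2d^2|u|^2,\\
\sum u(v)u(w)&=q^4(4Lf)^2+O(\varepsilon n^2d^2|u|^2),\\
\sum u(v)u(\phi)&=2q^4nd\sum_{e\in G}s_e^2+O(\varepsilon n^2d^2|u|^2).
\end{align*}
Suppose first that $d\le\varepsilon n$. Then each $v$ forms a cube with $(1-O(\varepsilon))n^2d^2$ of the at most $n^2d^2$ labelled switchings $w$. Also, each pair $(v,\phi)$ on six distinct vertices is completed by $nd-O(d^2)$ choices of $(w_3,w_4)$. The claim follows from $|ab|\le(a^2+b^2)/2$.

If $d>\varepsilon n$, sum over all $8$-tuples of vertices, writing the conditions not already implied by the factors $u(\cdot)$ as entries of $A$ and $\bar A$. Tuples with a repeated vertex contribute $O(n^3|u|^2)$. In the second sum these entries are the four $\bar A_{v_iw_i}$. In the third they are the five entries involving $w_3$ or $w_4$. For each such entry, with indices $y,z$, the rest of the summand is a function not involving $z$ times a function not involving $y$, each containing one factor $u(\cdot)$. By Cauchy--Schwarz, replacing the entry by $p$ or $q$ costs $O((\|W\|+1)n^3|u|^2)=O(\varepsilon n^2d^2|u|^2)$. The same replacement shows that each $v$ lies in $p^2q^6n^4+O(\varepsilon^3n^4)$ cubes. As $q\ge\frac12$, the claim follows.

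By~\eqref{eq:transfer}, Hoeffding's inequality and a net argument, $\Prob(\|W\|>\varepsilon^3n)\le e^{-\Omega(n^2)}$. Combining the claim with~\eqref{eq:bochner} and~\eqref{eq:cube}, and taking $\varepsilon$ small, we obtain
\begin{equation}\label{eq:curv}
nd\,\cE(f)\lesssim\E(Lf)^2+\eta\|f\|_\infty^2,
\end{equation}
where $\eta=0$ if $d\le\varepsilon n$ and $\eta=e^{-\Omega(n^2)}$ otherwise.

\emph{Integration.}
Let $f_t=e^{tL}f$. Then $\|f_t\|_\infty\le\|f\|_\infty$, $\frac{d}{dt}\Var f_t=-\cE(f_t)$ and $\frac d{dt}\cE(f_t)=-4\E(Lf_t)^2$. By~\eqref{eq:curv}, $\cE(f_t)\le e^{-\Omega(nd)t}\cE(f)+O(\eta)\|f\|_\infty^2$. If $\eta=0$, integrate over $[0,\infty)$. Otherwise integrate over $[0,1]$ and use $\Var f_1\le n^{O(1)}\cE(f_1)$.
\end{proof}

\section{Triangles}\label{sec:triangles}

\begin{lemma}[triangle count]\label{lem:triangles}
If $D\ge2$, then $\Var X_3\sim(D-1)^3(1-D/n)^3/6$. If $D\to\infty$, then $(X_3-\E X_3)/\sqrt{\Var X_3}\Rightarrow N(0,1)$.
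\end{lemma}

\begin{proof}
The triangle counts of a $d$-regular graph and its complement have a constant sum, so assume $d=D$. Gao proved both statements for $d=o(n^{2/5})$ \cite[Theorems~8 and~10]{GaoT}. We may thus assume $d\ge n^{0.35}$. All quantities below are at most $n^{20}$, so by~\eqref{eq:spectral} we may take $\|W\|=O(\sqrt d)$ when estimating expectations. We use Stein's method of exchangeable pairs. Put $X=X_3-\E X_3$, $\Gamma=\sum_\gamma(\nabla_\gamma X)^2$ and $\Lambda=pq(n^2-3n+3)\sim ndq$.

\emph{The drift.}
Let $\epsilon_{yz}$ be $-1$ on edges and $1$ on non-edges. Counting common neighbours gives
\begin{equation}\label{eq:gradX}
\nabla_vX=\sum_{x\notin v}(A_{xv_3}-A_{xv_1})(A_{xv_2}-A_{xv_4})=\sum_{yz\in\gamma}\epsilon_{yz}(W^2)_{yz}-2(W_{v_1v_3}+W_{v_2v_4}),
\end{equation}
where $v$ is a labelling of $\gamma$. The number $N_{yz}$ of switchings containing the pair $yz$ is $(\bar AA\bar A)_{yz}$ for an edge and $(A\bar AA)_{yz}$ for a non-edge. On $\one^\perp$ we have $A=W-pI$ and $\bar A=-W-qI$, so
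\[
\epsilon_{yz}N_{yz}=-\Lambda W_{yz}-(W^3)_{yz}+O\bigl(|(W^2)_{yz}|+1\bigr).
\]
The pair $yz$ is a diagonal of $m_{yz}^2$ switchings, where $m_{yz}=d-A_{yz}-(A^2)_{yz}=dq-(W^2)_{yz}+O(1)$. Sum~\eqref{eq:gradX} over $\gamma$, using $(W^2)_{yy}=dq$, $\sum|W_{yz}|\lesssim nd$ and $\sum|(W^2)_{yz}|\lesssim nd^2$. This gives
\[
LX=-\bigl(\tfrac12\Lambda+O(d)\bigr)\tr W^3-\tfrac12\tr W^5+O(nd^2+\tr W^4),
\]
where the coefficient of $\tr W^3$ does not depend on $G$. Now $\tr W^3-6X_3$ is constant and $\tr W^4\lesssim nd^2$. A switching changes $W$ by a matrix of bounded rank and norm, so it changes $\tr W^5$ by $O(d^2)$. Lemma~\ref{lem:poincare} gives $\Var\tr W^5\lesssim nd^5$. Since $\E LX=0$, we conclude that
\begin{equation}\label{eq:drift}
LX=-\Lambda'X+R,\qquad\Lambda'\sim3\Lambda,\qquad\E R^2=o(\Lambda^2d^3).
\end{equation}

\emph{The mean of $\Gamma$.}
Fix a tuple $v$ and condition on its being a switching. Let $S$ and $S'$ be the sets of $x\notin v$ at which the first and the second factor of the first sum in~\eqref{eq:gradX} are non-zero, and let $m=|S\cap S'|$. Given $S$ and $S'$, these two factors are independent uniform balanced signings of $S$ and $S'$. Hence the conditional mean of $(\nabla_vX)^2$ is
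\[
m+\frac{m(m-1)}{(|S|-1)(|S'|-1)}.
\]
The fraction is at most $2$. It is $O(m/d)$ unless $|(W^2)_{v_1v_3}|>d/4$, because $|S|=2m_{v_1v_3}-2$. There are $O(d^{-2}\tr W^4)=O(n)$ such exceptional pairs, and each is a diagonal of at most $d^2$ switchings.

By the symmetry of the signs, $\frac14\E\sum_vm$ is the expected number of paths $v_1v_2xv_3v_4$ in $G$ for which $v_1v_4$, $v_1x$, $v_4x$ and $v_2v_3$ are non-edges. Start from the $nd^4$ walks of length four, and replace these four entries of $\bar A$ by $q$ in the order listed. Each time both indices range over neighbourhoods, so the error is $O(\|W\|nd^3)$. Therefore $\E\Gamma\sim nd^4q^4$.

\emph{The variance of $\Gamma$.}
A switching $\delta$ affects only those $\gamma$ with which it shares a vertex. There are $O(nd^2)$ of them, and each $\nabla_\gamma X$ changes by $O(1)$. It creates or destroys only the $O(nd)$ switchings with which it shares a pair, and for these we use $(\nabla_\gamma X)^2\le2d|\nabla_\gamma X|$. By Cauchy--Schwarz, $\cE(\Gamma)\lesssim(nd^2)^2(n^2d^2+\E\Gamma)$. Lemma~\ref{lem:poincare} gives $\Var\Gamma\lesssim n^3d^5+n^2d^7=o((\E\Gamma)^2)$.

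\emph{Conclusion.}
From $\E[XLX]=-\frac12\E\Gamma$ and~\eqref{eq:drift} we get $s^2:=\Var X\sim\E\Gamma/(6\Lambda)\sim d^3q^3/6$. If $h$ and its first two derivatives are bounded, then reversibility and $|\nabla_\gamma X|\le2d$ give
\[
\E[h(X/s)LX]=-\frac1{2s}\E[h'(X/s)\Gamma]+O(d\,\E\Gamma/s^2).
\]
Divide by $-\Lambda's$ and note that $d/s\to0$. It follows that $\E[(X/s)h(X/s)-h'(X/s)]\to0$, which is Stein's criterion for normality.
\end{proof}

\section{The second moment}\label{sec:second}

The aim of this section is the following restatement of~\eqref{eq:main}.

\begin{lemma}[regression on triangles]\label{lem:second}
If $d\ge3$ and $D\ge2$, then $\Var(Y_k+X_3/d^3)\lesssim D^3/d^7$.
\end{lemma}

Since $Z_k=Z_{d-k}$, we assume throughout the section that $k\le d/2$. We write $Z=Z_k$, $Y=Y_k$ and $\lambda=k/d$.

\subsection{Small degrees}

In a \emph{coloured pairing}, vertex $x$ carries $g^i_x$ points of colour $i$. The $M_i=\sum_xg_x^i$ points of each colour are matched uniformly, independently for different colours. Define
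\[
T_{ij}=\frac1{M_j}\sum_xg_x^i\bigl(g_x^j-\one\{i=j\}\bigr),\qquad\nu(T)=\tfrac12\tr T+\tfrac14\tr T^2 .
\]

\begin{lemma}\label{lem:coloured}
Let $d\le n^{1/100}$. Suppose that there are at most four colours, that $\sum_ig_x^i\le d$ for all $x$, and that each $M_i$ is even and at least $n/(2d)$. The probability that the coloured pairing is simple and avoids a given set of at most six edges is $\exp(-\nu(T)+O(n^{-1/3}))$.
\end{lemma}

\begin{proof}
Let $Q$ be a graph of maximum degree $O(d)$. By McKay's formula \cite[Theorem~4.6]{McKay}, the pairing of colour $i$ is simple and avoids $Q$ with probability
\[
\exp\Bigl(-\tfrac12T_{ii}-\tfrac14T_{ii}^2-\frac1{M_i}\sum_{xy\in Q}g_x^ig_y^i+O(d^4/M_i)\Bigr).
\]
Reveal the colours in order, taking for $Q$ the given edges and the earlier colours. The given edges contribute $O(d^3/n)$ to the last sum, including its factor $1/M_i$. In the unconditioned pairing, the contribution of an earlier colour $j$ has mean $\frac12T_{ij}T_{ji}+O(d^3/n)$, and re-pairing two pairs changes it by $O(d^3/n)$. By Azuma's inequality for pairings \cite[Theorem~2.19]{Wormald}, it is within $n^{-1/3}$ of its mean except with probability $O(e^{-n^{1/4}})$. This probability is negligible because $\nu(T)=O(d^2)$.
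\end{proof}

\begin{lemma}\label{lem:small}
If $2\le d\le n^{1/100}$, then~\eqref{eq:mean} holds. If also $d\ge3$, then
\[
\Var(Y+X_3/d^3)=\frac1{8d^4}+O(d^{-5}).
\]
\end{lemma}

\begin{proof}
Write $\E_P$ for expectation in the ordinary pairing model. That model has one colour and $T_0=(d-1)$. A pairing with one marked $k$-factor has two colours and
\[
T_1=\begin{pmatrix}k-1&k\\d-k&d-k-1\end{pmatrix},
\]
with eigenvalues $d-1$ and $-1$. By Lemma~\ref{lem:coloured}, $\E Z=\E_PZ\cdot\exp(\nu(T_0)-\nu(T_1)+O(n^{-1/3}))$. Here $\nu(T_0)-\nu(T_1)=\frac14$. With $M(2j)=(2j-1)!!$ we have $\E_PZ=\binom dk^nM(kn)M((d-k)n)/M(dn)$, and Stirling's formula gives~\eqref{eq:mean}.

\emph{Triangles.}
The two pairing models have $\frac16\tr T_r^3\,(1+O(1/n))$ triangles on average, for $r=0,1$; see the proof of \cite[Lemma~3.1]{AH}. In the first, the expected number of ordered pairs of distinct triangles with simple union is $(d-1)^6/36+O(d^6/n)$. Conditioning on one or two triangles changes $\nu(T)$ by $O(d^4/n)$. So by Lemma~\ref{lem:coloured} the same values hold for simple graphs, up to factors $1+O(n^{-1/3})$. The difference of the two means is $\Cov(Y,X_3)$. Thus
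\begin{equation}\label{eq:smallcov}
\Cov(Y,X_3)=-\tfrac16+O(d^3n^{-1/3}),\qquad\Var X_3=\tfrac16(d-1)^3+O(d^6n^{-1/3}).
\end{equation}

\emph{The overlap sum.}
Let $H_1,\dots,H_n$ be independent copies of the overlap $H$ of two independent uniform $k$-subsets of a $d$-set, and let $S=\sum_xH_x$. The mean of $H$ is $\mu=k^2/d$ and its variance is $\varsigma^2=k^2(d-k)^2/(d^2(d-1))\in[1/(4d),d]$. We quote the following from \cite[Lemmas~4.2--4.5]{AH}; these statements involve no limit.
\begin{itemize}
\item $\E_PZ^2/(\E_PZ)^2=\E R(S)$, where $R$ vanishes at odd integers and, for even $m$,
\[
R(m)=\frac{M(m)M(kn-m)^2M((d-2k)n+m)M(dn)}{M(kn)^2M((d-k)n)^2}\le32e^{ng(m/n)} .
\]
Here $g(\mu)=g'(\mu)=0$ and $g''(s)=\frac1{2s}+\frac1{k-s}+\frac1{2(d-2k+s)}$.
\item $H$ is a sum of independent Bernoulli variables.
\item If $\rho$ is the Legendre transform of $K(\theta)=\log\E e^{\theta H}$, then $\Phi=g-\rho$ is concave on $[0,k]$, with $\Phi(\mu)=\Phi'(\mu)=0$ and $-\Phi''(\mu)=a:=(d-2)/(2(d-1)\varsigma^2)$.
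\end{itemize}
Consider the window $|s-\mu|\le n^{-2/5}$. The Bernoulli representation gives $|K'''|\le K''$. So in the window $K''$ at the tilt with mean $s$, and also $g''(s)$ and $\Phi''(s)$, are within factors $1+O(dn^{-2/5})$ of their values at $\mu$. A Bernoulli sum with variance $V$ and integer mean equals its mean with probability $(2\pi V)^{-1/2}(1+O(V^{-1/2}))$, with an absolute constant (Platonov's bound; see~\cite{Pitman}). By tilting and Stirling's formula, for even $ns$ in the window,
\[
\Prob(S=ns)R(ns)=\bigl(1+O(n^{-1/6})\bigr)(\pi n\varsigma^2)^{-1/2}e^{-an(s-\mu)^2/2}.
\]
These terms sum to $(2a\varsigma^2)^{-1/2}+O(n^{-1/6})=\sqrt{(d-1)/(d-2)}+O(n^{-1/6})$. Outside the window each term is at most $32e^{n\Phi(s)}\le32\exp(-n^{1/5}/(10d))$, by concavity.

\emph{Simplicity.}
The count behind $\E R(S)$ is over pairings with two marked factors. Given the overlaps, such a pairing is a coloured pairing with degrees $(H_x,k-H_x,k-H_x,d-2k+H_x)$. Suppose that $S/n$ is in the window and $|\sum_xH_x^2-n\E H^2|\le n^{2/3}$. Then its matrix is $T_2+O(dn^{-1/3})$, where $T_2=T_1\otimes T_1/(d-1)$ because the two subsets are independent. So it is simple with probability $\exp(-\nu(T_2)+O(d^2n^{-1/3}))$.

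By Hoeffding's inequality, the condition on $\sum H_x^2$ fails with probability at most $2\exp(-n^{1/3}/d^4)$, while $R\le\exp(O(dn^{1/5}))$ in the window. Thus all other overlaps contribute $\exp(-n^{\Omega(1)})$ relative to $e^{-\nu(T_2)}=e^{-O(d^2)}$. Since $\tr T_2^i+\tr T_0^i-2\tr T_1^i=(d-1)^{-i}$, we obtain
\begin{align*}
\E Y^2&=\sqrt{\frac{d-1}{d-2}}\exp\Bigl(-\frac1{2(d-1)}-\frac1{4(d-1)^2}\Bigr)+O(n^{-1/6})\\
&=1+\frac1{6(d-1)^3}+\frac1{8d^4}+O(d^{-5}).
\end{align*}
Together with~\eqref{eq:smallcov}, this proves the lemma.
\end{proof}

\subsection{Reduction to expanders}

\emph{From here to the end of the section we assume $d\ge n^{1/200}$.} Call a $d$-regular graph an \emph{expander} if $\|W\|\le d^{0.99}$. A switching changes $\|W\|$ by at most $2$. Let $F$ be a uniformly random $k$-factor of $G$ and let $R=G\setminus F$. We identify these graphs with their adjacency matrices. Put $U=(\lambda^\lambda(1-\lambda)^{1-\lambda})^{-dn/2}$.

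We use the following standard consequence of decomposing vectors into level sets (see~\cite{BN}). If an $n\times n$ matrix $Q$ satisfies $|Q(S,T)|\le K\sqrt{|S||T|}$ for all $S,T\subseteq[n]$, where $Q(S,T)=\one_S^{\mathsf T}Q\one_T$, then $\|Q\|\lesssim K\log n$.

\begin{lemma}\label{lem:expander}
\begin{enumerate}
\item[\textup{(a)}] Always $Z(G)\le U$. If $G$ is an expander, then $Z(G)\ge Ue^{-O(n\log n)}$. In particular, $\|Y\|_\infty\le e^{O(n\log n)}$.
\item[\textup{(b)}] If $G$ is an expander, then $\|R/(d-k)-J/n\|\le d^{-1/300}$ with probability at least $1-e^{-n}$ over $F$.
\item[\textup{(c)}] For $r\in\{2,4\}$, let $\Prob_r$ be the law of $G(n,d)$ reweighted by $Z^r$. Then $\Prob_r(\|W\|>d^{0.98})\le n^{-\omega(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Keep each edge of $G$ independently with probability $\lambda$. The result is $k$-regular with probability $Z(G)/U$, which gives the upper bound.

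For the lower bound we pass to a bipartite graph, as in Petersen's theorem; compare~\cite{Lee}. If $d$ or $k$ is odd, then $n$ is even. A $d$-regular graph of even order whose non-trivial eigenvalues are at most $d-2$ in absolute value has a perfect matching \cite[Theorem~4.3]{KS}. So we can remove at most two perfect matchings from $G$, putting one of them into the factor if $k$ is odd. It remains to count $2h$-factors of a $2m$-regular graph, where $2m\ge d-2$ and $2h\in\{k-1,k\}$. An Eulerian orientation turns this graph into an $m$-regular bipartite graph with parts of size $n$, whose $h$-factors give distinct $2h$-factors.

Their number is the coefficient of $\prod_yz_y^h$ in $P(z)=\prod_xe_h(z_y:y\sim x)$, where $e_h$ is the elementary symmetric polynomial. For a homogeneous real stable polynomial $P$ with non-negative coefficients, Gurvits~\cite{Gurvits} proved that this coefficient is at least $(h^he^{-h}/h!)^n\inf_{z>0}P(z)/\prod_yz_y^h$. By the AM--GM inequality the infimum here is $\binom mh^n$. This gives $Z(G)\ge Ue^{-O(n\log n)}$. By~\eqref{eq:spectral}, the same lower bound holds for $\E Z$.

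(b) It suffices to show that $Q=F-\lambda A$ satisfies $|Q(S,T)|\lesssim d^{0.995}\sqrt{|S||T|}$ for all $S,T$. If $|S||T|\le n^2d^{-0.01}$, this follows from
\[
|Q(S,T)|\le A(S,T)\le d|S||T|/n+(\|W\|+1)\sqrt{|S||T|}.
\]
Otherwise, for independently kept edges, Hoeffding's inequality bounds the failure probability by $2\exp(-nd^{0.98})$. By (a), conditioning on regularity and taking a union bound over $S,T$ cost only $e^{O(n\log n)}$.

(c) We first show that, with $\Prob_r$-probability $1-n^{-\omega(1)}$,
\begin{equation}\label{eq:sparse}
\text{every set of $s\le nd^{-0.3}$ vertices spans $O(d^{0.95}s)$ edges.}
\end{equation}
This is trivial for $d>n/20$, so let $d\le n/20$. Let $Q$ be a set of at most $2nd^{0.65}$ pairs, and let $e$ be a pair outside $Q$.

Suppose that $k\ge d^{0.95}$ and $G\supseteq Q+e$. Consider the at most $nd$ switchings that remove $e$ and keep $Q$. For each $k$-factor of $G$, at least $kn/2$ of them remove either two edges of the factor or none. Such a switching carries the factor to a $k$-factor of $G^\gamma$, injectively. Hence $\sum_\gamma Z(G^\gamma)\ge\frac12knZ(G)$, and by convexity $\sum_\gamma Z(G^\gamma)^r\ge nd(\lambda/2)^rZ(G)^r$. Each graph arises from at most $d^2$ pairs $(G,\gamma)$. By induction on $|Q|$, it follows that $\Prob_r(Q\subseteq G)\le(16d^{1.2}/n)^{|Q|}$.

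Suppose that $k<d^{0.95}$. View $\Prob_r$ as the marginal of a uniform tuple $(G,F_1,\dots,F_r)$, and let $G^*=G\setminus\bigcup F_i$. At least $nd/5$ switchings remove $e$ and another edge of $G^*\setminus Q$, and they leave the $F_i$ intact. So $\Prob_r(Q\subseteq G^*)\le(5d/n)^{|Q|}$. Moreover, $G\setminus G^*$ has maximum degree at most $4d^{0.95}$.

In both cases, take a union bound over $s$-sets and over sets of $m=\lceil d^{0.95}s\rceil$ pairs inside them. It is at most $n^s(O(sd^{0.25}/n))^m\le n^s(O(d^{-0.05}))^m$, which proves~\eqref{eq:sparse}.

We now check that $|W(S,T)|\lesssim d^{0.975}\sqrt{|S||T|}$ whenever $|S|\le|T|$. If $|S|\le d^{-0.05}|T|$, use $|W(S,T)|\le2d|S|$. If not, and $|T|\le nd^{-0.3}/2$, use~\eqref{eq:sparse}. In the remaining case the allowed deviation is $\Omega(nd^{0.65})$. In $G(n,p)$ it is exceeded with probability $\exp(-\Omega(nd^{0.3}))$, by Bernstein's inequality. By (a) and~\eqref{eq:transfer}, passing to $\Prob_r$ and taking a union bound cost only $e^{O(n\log n)}$.
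\end{proof}

\subsection{Edge probabilities in an expander}

Fix an expander $G$. A \emph{pattern} $\Pi$ is a graph of bounded size whose vertices are called \emph{roots}. Given an embedding of $\Pi$ in $G$, put
\[
y(\Pi)=\lambda^{-e(\Pi)}\,\Prob(\Pi\subseteq F).
\]
A \emph{diagram} over $\Pi$ is a simple graph $H$ that contains the roots, shares no edge with $\Pi$, and has a root in each component. Let $\tau_H$ be $d^{-e(H)}$ times the number of injective extensions of the embedding that map $H$ into $G$. If $H$ has $v(H)$ non-root vertices, its \emph{excess} is $\chi(H)=e(H)-v(H)\ge0$. Clearly $\tau_H\le d^{-\chi(H)}$.

A \emph{diagram sum} is a sum $\sum c_H\tau_H$ over diagrams of bounded size, whose coefficients $c_H=O(1)$ may depend on $d$ and $k$ but \emph{not on $n$, $G$ or the embedding}. In this subsection constants may depend on the pattern and on the required precision.

\begin{lemma}[expansion]\label{lem:expansion}
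For every pattern $\Pi$ and every fixed $M\ge0$, there is a diagram sum $\Sigma$ such that $y(\Pi)=1+\Sigma/k+O(d^{-M})$.
\end{lemma}

\begin{proof}
Let $e=ab$ be an edge of $G$ joining two roots and not in $\Pi$. We derive a recursion for $y(\Pi+e)$. Write $F_\Pi=\one\{\Pi\subseteq F\}$, $\hat F=F/k$ and $\hat R=R/(d-k)$. Both matrices are symmetric and stochastic.

\emph{Flipping a trail.}
Let $m$ be a large odd constant. Give a walk of length $m$ from $a$ to $b$ the weight obtained by multiplying entries of $\hat R,\hat F,\hat R,\dots,\hat R$ along it. We speak of its $R$-steps and $F$-steps. Let $T^+$ be $n$ times the total weight of the walks that repeat no edge and avoid the edges of $\Pi+e$. Define $T^-$ in the same way from $\hat F,\hat R,\dots,\hat F$. Such a walk forms a closed trail with $e$, and exchanging $F$ and $R$ along a closed alternating trail preserves degrees. Therefore
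\begin{equation}\label{eq:flip}
(d-k)\,\E[F_\Pi F_eT^+]=k\,\E[F_\Pi(1-F_e)T^-].
\end{equation}
In the next two paragraphs $F$ satisfies Lemma~\ref{lem:expander}(b). The other factors contribute $e^{-n}n^{O(1)}$.

\emph{Inclusion--exclusion.}
A \emph{coincidence} is the condition that two given steps use the same edge, or that a given step uses a given edge of $\Pi+e$. Then $T^\pm=\sum_I(-1)^{|I|}T_I^\pm$, where $I$ runs over sets of coincidences and $T^\pm_I$ counts the walks satisfying all of them, with the same weights. A step is \emph{marked} if it occurs in $I$. It is a \emph{repeat} if its edge lies in $\Pi+e$ or was used earlier.

At least half of the marked steps are repeats. An alternating walk cannot backtrack. So if step $i\ge2$ is a repeat, then step $i$ or step $i-1$ is an $R$-step that lands on a root or on a vertex already visited. For the alternating random walk from $a$, each $R$-step does this with conditional probability $O(1/d)$. Since $n\le d^{200}$, there is a constant $M_0$, independent of $m$, such that terms with more than $M_0$ marked steps are $O(d^{-M-e(\Pi)})$.

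Any other term has a maximal run of at least $(m-M_0)/(M_0+1)$ unmarked steps; choose one by a fixed rule. An alternating product of $j$ matrices $\hat F,\hat R$ has entries $1/n+O(d^{-(j-1)/600})$. For large $m$, summing over the run thus cancels the factor $n$, with error $O(d^{-M-e(\Pi)})$. What remains is the probability $\tilde T_I^\pm$ that two independent alternating random walks, one from $a$ and one from $b$, satisfy $I$. Each of them is empty or ends with a marked step. We reveal the walk from $a$ first, and define repeats accordingly. Note that $\tilde T^\pm_\emptyset=1$, and that $n$ no longer appears.

\emph{A first bound.}
In $\tilde T^+_I$ both walks begin with $R$-steps. So every repeat forces an $R$-step to land on a root or a visited vertex, and $T^+=1+O(1/d)$. Also $T^-\le1+o(1)$. By~\eqref{eq:flip}, $y(\Pi+e)\lesssim y(\Pi)+1$. By induction on the number of edges, $y=O(1)$ for every pattern. This is the case $M=0$ of the lemma.

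\emph{The recursion.}
Divide~\eqref{eq:flip} by $k\lambda^{e(\Pi)}$. The terms with $I=\emptyset$ give $(1-\lambda)y(\Pi+e)$ on the left and $y(\Pi)-\lambda y(\Pi+e)$ on the right. Split every other term according to which vertices of the two walks coincide with each other and with the roots. The edges used outside $\Pi+e$ form a diagram $H$. Write $1-F_f$ for each $R$-edge $f$, expand, and take expectations.

The first use of an edge of $H$ contributes a coefficient $\lambda/k$, $1/(d-k)$ or $-\lambda/(d-k)$, and each of these is $O(1/d)$. A repeat contributes $1/k$ if it is an $F$-step and $1/(d-k)\le1/k$ if it is an $R$-step. There is at least one repeat. We obtain
\begin{equation}\label{eq:recursion}
y(\Pi+e)=\Bigl(1+\frac{c_0}k\Bigr)y(\Pi)+\frac1k\sum c\,d^{-e(H)}\sum_\varphi y(\varphi(\Pi'))+O(d^{-M}).
\end{equation}
The first sum has boundedly many terms, and $c_0,c=O(1)$ do not depend on $n$. The map $\varphi$ runs over the extensions counted by $\tau_H$. The pattern $\Pi'$ has vertex set $V(H)$ and consists of $\Pi$, possibly $e$, and some edges of $H$. The terms with $H$ edgeless and $\Pi'=\Pi$ have been collected in $c_0$.

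We claim that every term of the first sum satisfies
\begin{equation}\label{eq:contract}
|c|\,d^{-\chi(H)}/k=O(1/d).
\end{equation}
This is clear if $\chi(H)\ge1$ or if some $R$-step is a repeat. Otherwise $H$ is a forest with one root in each tree, and a walk that enters a tree moves away from its root until it stops. Suppose that a walk enters a tree. Its last step is marked, so the other walk uses the same edge, and hence follows the same path from the same root. As $a\ne b$, one of the walks reached this root along an edge of $\Pi+e$. That step is a repeat, hence an $F$-step, so the first edge of the path is an $R$-edge. Both walks use it, which is a contradiction. Thus $H$ is edgeless and all steps are $F$-steps. This happens only in $T^-$, where the resulting multiple of $y(\Pi+e)$ is $O(\lambda/k)=O(1/d)$. This proves~\eqref{eq:contract}.

\emph{Iteration.}
Suppose the lemma holds with error $O(d^{-M+1})$ for all patterns. We prove it with error $O(d^{-M})$ by induction on the number of edges, starting from $y=1$ for edgeless patterns. In~\eqref{eq:recursion}, use the inner induction for $y(\Pi)$ and the outer one for each $y(\varphi(\Pi'))$. By~\eqref{eq:contract}, the total error is $O(d^{-M})$. Summing a diagram over $\Pi'$ against $d^{-e(H)}\sum_\varphi$ gives its union with $H$. An edge that then occurs twice, or that lies in $\Pi+e$, is deleted and leaves a factor $1/d$. So the result has the required form.
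\end{proof}

\subsection{The effect of one switching}

Assume from now on that $D\ge2$. Let $B$ be $G$ if $d=D$, and the complement of $G$ otherwise. For a labelled switching $v$, we consider \emph{$B$-diagrams} with roots $v_1,\dots,v_4$ and with no edge on the $4$-cycle of $v$. If $B\ne G$, so that $d\ge(n-1)/2$, we allow $c(H)\ge0$ components without a root; otherwise $c(H)=0$. Let $\tau^B_H$ be $d^{-e(H)-c(H)}$ times the number of rooted embeddings of $H$ in $B$, and put $\chi(H)=e(H)-v(H)+c(H)$. Again $\tau_H^B\lesssim d^{-\chi(H)}$.

For $j\ge2$, let $P_j(xy)$ count the paths of length $j$ in $B$ between the roots $x,y$ that meet no other root. Set
\[
\Delta_j=d^{-j}\bigl(P_j(v_2v_3)+P_j(v_4v_1)-P_j(v_1v_2)-P_j(v_3v_4)\bigr).
\]
For either choice of $B$, we have $\Delta_2=d^{-2}\nabla_vX_3$.

\begin{lemma}\label{lem:switch}
There are coefficients $b_j,c_H=O(1)$, of which boundedly many are non-zero, such that whenever $G$ and $G^v$ are expanders,
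\begin{equation}\label{eq:score}
\frac{\nabla_vZ}{Z}=\frac{1+O(1/d)}d\Bigl(\sum_{j\ge2}b_j\Delta_j+\sum_{\chi(H)\ge2}c_H\tau_H^B\Bigr)+O(n^{-10}).
\end{equation}
In particular, $\nabla_vZ/Z=O(1/d)$. Moreover, $b_2=\alpha+O(1/d)$, where $\alpha=\alpha(d,k)=O(1)$ does not depend on $n$.
\end{lemma}

\begin{proof}
Let $\Psi(G,v)=\Prob(v_1v_2,v_3v_4\notin F)$, and let $v'=(v_3,v_2,v_1,v_4)$, which is a labelled switching of $G^v$. Both $Z(G)\Psi(G,v)$ and $Z(G^v)\Psi(G^v,v')$ count the $k$-factors of $G\cap G^v$. Hence
\begin{equation}\label{eq:ratio}
\frac{\nabla_vZ}Z=\frac{\Psi(G,v)-\Psi(G^v,v')}{\Psi(G^v,v')}.
\end{equation}
Apply Lemma~\ref{lem:expansion} with $M=2000$ to the three patterns formed by one or both of $v_1v_2,v_3v_4$. Since $\lambda/k=1/d$,
\[
\Psi(G,v)=(1-\lambda)^2+\frac1d\sum c_H\tau_H+O(n^{-10}).
\]
The states of the four pairs of $v$ are known, so we may assume that no $H$ contains one of them. Then each $\tau_H$ depends only on $G\cap G^v$.

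\emph{Removing leaves.}
Let $z$ be a non-root leaf of $H$ attached to $x$. Once the other vertices are embedded, $z$ can be any neighbour of $x$ not yet used. Therefore
\begin{equation}\label{eq:leaf}
\tau_H=(1-O(1/d))\,\tau_{H-z}-\sum_{x'}\tau_{H-z+xx'},
\end{equation}
where $xx'$ runs over the pairs at $x$ that are neither in $H$ nor on the $4$-cycle. The diagrams in the sum have excess $\chi(H)+1$. Repeating this, we may assume that no diagram has a non-root leaf. Excess $0$ then means that $H$ is edgeless. Excess $1$ means that $H$ is a path between two roots, or a cycle attached to one root, directly or by a path.

\emph{Symmetry.}
The value $\Psi(G,v)$ is the same for the four labellings of the switching, so we may average the coefficients over them. Afterwards a diagram attached to one root has the same coefficient at each root. The paths of length $j$ have one coefficient $\beta_j$ on $v_1v_2$ and $v_3v_4$, another $\beta_j'$ on $v_2v_3$ and $v_4v_1$, and a third on the diagonals. In $\Psi(G,v)-\Psi(G^v,v')$, the constants, the one-root diagrams of excess $1$ and the diagonal paths all cancel. For $B=G$, \eqref{eq:ratio} now gives~\eqref{eq:score} with $b_j=(\beta_j'-\beta_j)/(1-\lambda)^2$. Define $\alpha$ to be this value of $b_2$. None of the operations involved $n$.

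\emph{Passing to the complement.}
If $B\ne G$, write each edge indicator of $G$ as one minus that of $B$. This gives
\[
\tau_H=\sum_{H'}(-1)^{e(H')}d^{-(\chi(H)-\chi(H'))}\tau^B_{H'},
\]
summed over the spanning subgraphs $H'$ of $H$, all of which have $\chi(H')\le\chi(H)$. Isolated non-root vertices contribute bounded constant factors. Remove leaves as in~\eqref{eq:leaf}, with first coefficient $(D-O(1))/d$. Each term in the sum of~\eqref{eq:leaf} now either gains one unit of excess or gains a factor $1/d$.

The only new diagrams of excess $1$ are cycles without a root, and they cancel in the difference. A term of excess $1$ whose coefficient is not $O(1/d)$ comes from some $H'$ with $\chi(H')=\chi(H)=1$ by deleting leaves and isolated vertices. Such an $H'$ keeps the cycle, or the path between roots, of $H$. So the coefficient of a path of length $2$ changes by only $O(1/d)$. The symmetry argument applies as before.
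\end{proof}

\subsection{Mean squares of the diagrams}

Let $\sqrt D\le\rho\le d^{0.99}$. Call $(G,v)$ \emph{$\rho$-good} if both $G$ and $G^v$ satisfy $\|W\|\le\rho$. For a weight $w\ge0$, define
\[
\langle h\rangle_w=\frac1{(nD)^2}\,\E\Bigl[w(G)\sum_{v:\ (G,v)\ \rho\text{-good}}h(G,v)\Bigr].
\]
A graph has at most $(nD)^2$ labelled switchings.

\begin{lemma}\label{lem:squares}
\begin{enumerate}
\item[\textup{(a)}] If $w(G^v)\lesssim w(G)$ for all $\rho$-good pairs, then for fixed $j\ge2$,
\[
\langle\Delta_j^2\rangle_w\lesssim\frac{D\min\{\rho,D\}^{2j-2}+D^{2j-3}}{nd^{2j}}\,\E w .
\]
\item[\textup{(b)}] If $w=Z^r$ with $r\in\{2,4\}$ and $H$ is a fixed $B$-diagram with $\chi(H)\ge2$, then
\[
\langle(\tau_H^B)^2\rangle_w\lesssim\frac{D^2}{nd^5}\,\E w .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It suffices to bound the mean square of $P_j(xy)-D^j/n$ for each pair $xy$ of the $4$-cycle. The involution $(G,v)\mapsto(G^v,v')$ preserves these path counts and changes $w$ by a bounded factor. So we may assume $xy\notin B$. Let $x'$ and $y'$ be the other two roots, with $xx',yy'\in B$. With $B_0=B-DJ/n$,
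\[
P_j(xy)-D^j/n=(B_0^j)_{xy}-N,
\]
where $N$ counts the walks of length $j$ in $B$ from $x$ to $y$ that repeat a vertex or visit $x'$ or $y'$.

The pair $xy$ lies in at most $D^2$ switchings. Also $\tr B_0^2\le nD$ and $\|B_0\|\le\min\{\rho+1,D\}$. Hence $\sum_v(B_0^j)_{xy}^2\lesssim nD^3\min\{\rho,D\}^{2j-2}$.

In a walk counted by $N$, one internal vertex is determined by earlier vertices and the roots, so $N\lesssim D^{j-2}$. Given $x$ and $x'$, there are $O(D^{j-1})$ walks from $x$ that repeat a vertex or visit $x'$. Each determines $y$ and leaves $D$ choices for $y'$. Walks visiting $y'$ are counted from the other end. So $\sum_vN\lesssim nD^{j+1}$, and $\sum_vN^2\lesssim nD^{2j-1}$.

(b) For a bounded set $Q$ of pairs, we claim that $\Prob_r(Q\subseteq B)\lesssim(D/n)^{|Q|}$. This is trivial if $D\ge n/20$. Otherwise let $e\in Q$, and consider a graph with $Q\subseteq B$ and $\|W\|\le d^{0.98}$. It has at least $nD/2$ switchings that remove $e$ from $B$ and keep $Q-e$. By Lemma~\ref{lem:switch} they change $Z$ by a factor $1+O(1/d)$, and each graph arises from at most $D^2$ of them. The claim follows by induction and Lemma~\ref{lem:expander}(c).

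Apply the claim to the edges of $H$ and the two edges of $v$ in $B$. This gives $\langle\tau_H^B\rangle_w\lesssim(D/d)^{e(H)}n^{-\chi(H)}\E w\le D^2d^{-2}n^{-2}\E w$. Finally, $\tau_H^B\lesssim d^{-2}$ and $d\le n$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:second}}

\begin{proof}[Proof of Lemma~\ref{lem:second}]
By Lemma~\ref{lem:small}, we may keep the assumption $d\ge n^{1/200}$. We apply Lemma~\ref{lem:poincare} twice. By Lemma~\ref{lem:expander}(a), its error term is negligible both times.

\emph{Concentration.}
Take $\rho=d^{0.99}$ and $r\in\{2,4\}$. Lemmas~\ref{lem:switch} and~\ref{lem:squares} give $\langle(\nabla_vZ/Z)^2\rangle_{Z^r}\lesssim\E Z^r/(nd^3)$. In a pair that is not $\rho$-good, both graphs have $\|W\|>d^{0.98}$. By Lemma~\ref{lem:expander}(c), such pairs contribute $n^{-\omega(1)}\E Z^r$ to $\cE(Z^{r/2})$. Hence
\[
\Var Z^{r/2}\lesssim nD\cdot\frac{\E Z^r}{nd^3}\le\frac{\E Z^r}{d^2}.
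\]
Taking $r=2$ and then $r=4$, we obtain
\begin{equation}\label{eq:crude}
\Var Y\lesssim d^{-2},\qquad\E Y^4\lesssim1 .
\end{equation}

\emph{The linear term.}
Now take $\rho=C_0\sqrt D+2$, where we may assume $C_0\ge1$, and $f=Y-\alpha X_3/d^3$. By~\eqref{eq:spectral}, \eqref{eq:crude} and Cauchy--Schwarz, pairs that are not $\rho$-good contribute $O(n^{-30})$ to $\cE(f)$. Put $w=(Y-1)^2+d^{-2}$. Then $\E w\lesssim d^{-2}$, and $w(G^v)\lesssim w(G)$ on good pairs by Lemma~\ref{lem:switch}. On these pairs, \eqref{eq:score} and $\nabla_vX_3=d^2\Delta_2$ give
\[
|\nabla_vf|\lesssim\frac{\sqrt w}d|\Delta_2|+\frac Yd\Bigl(\sum_{j\ge3}|\Delta_j|+\sum_{\chi(H)\ge2}\tau_H^B\Bigr)+Yn^{-10},
\]
where the sums are over the terms present in~\eqref{eq:score}. By Lemma~\ref{lem:squares}, $\langle\Delta_2^2\rangle_w\lesssim D^2/(nd^6)$. By the same lemma, each term in the brackets has mean square $O(D^2/(nd^5))$ with respect to the weight $Y^2$. So $\cE(f)\lesssim(nD)^2D^2/(nd^7)$, and
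\begin{equation}\label{eq:alpha}
\Var\bigl(Y-\alpha(d,k)X_3/d^3\bigr)\lesssim D^3/d^7 .
\end{equation}

\emph{The value of $\alpha$.}
Keep $d$ and $k$, and choose an even $n'$ with $d^{100}\le n'\le d^{200}$. Both~\eqref{eq:alpha} and Lemma~\ref{lem:small} apply to $G(n',d)$, and $\alpha$ is unchanged. Subtracting the two approximations gives $(\alpha+1)^2\Var X_3/d^6\lesssim d^{-4}$ in $G(n',d)$. By Lemma~\ref{lem:triangles}, $(\alpha+1)^2\lesssim1/d$. Returning to $G(n,d)$, where $\Var X_3\lesssim D^3$, we may therefore replace $\alpha$ by $-1$ in~\eqref{eq:alpha}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Inequality~\eqref{eq:main} is Lemma~\ref{lem:second} when $D\ge2$, and its left side is zero when $D\le1$. Together with Lemma~\ref{lem:triangles}, it gives
\begin{equation}\label{eq:conc}
\Var Y_k\lesssim d^{-3}
\end{equation}
for all $d\ge3$ and all $k$.

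\medskip\noindent
\emph{Step 1: proof of \textup{(ii)--(iv)}.}
Let $d\to\infty$ and $D\ge2$. By Lemma~\ref{lem:triangles}, $\Var(X_3/d^3)\sim\sigma^2$, and the right side of~\eqref{eq:main} is $O(\sigma^2/d)$. This proves~(ii), the normal limit in~(iii), and~(iv). If $D$ is constant, then $-(X_3-\E X_3)$ is the centred triangle count of the complement, which is a random $D$-regular graph. That count converges in distribution, with its mean, to $\mathrm{Poisson}((D-1)^3/6)$ \cite{Wormald}. This completes~(iii).

\medskip\noindent
\emph{Step 2: proof of \textup{(i)}.}
For positive integers $a_1,\dots,a_m$ with sum $n-1$ and all $a_in$ even, let $N(a_1,\dots,a_m)$ count the ordered partitions of $K_n$ into spanning regular graphs of these degrees. With $p_i=a_i/(n-1)$, put
\[
r(a_1,\dots,a_m)=N(a_1,\dots,a_m)\Big/\Bigl[\bigl(\sqrt2\,e^{1/4}\bigr)^{m-1}\Bigl(\prod_ip_i^{p_i}\Bigr)^{\binom n2}\binom{n-1}{a_1,\dots,a_m}^n\Bigr].
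\]
This function is symmetric, and $r(a,b)\to1$ by~\eqref{eq:RG}. That settles $d=n-1$. Otherwise let $(a,b,c)=(k,d-k,n-1-d)$. Then $\E Z_k=N(a,b,c)/N(a+b,c)$, so~\eqref{eq:mean} is equivalent to $r(a,b,c)\to1$.

This limit holds if two of the arguments are at least $n/7$, by \cite[Theorem~1.7]{IMSZ}. It also holds if two of them have sum at most $n^{1/100}$, by Lemma~\ref{lem:small}. By symmetry, it remains to treat $a,b<n/7$ with $a+b>n^{1/100}$.

For four parts and $G\sim G(n,a_1+a_2)$ with complement $\bar G$, we have
\[
N(a_1,a_2,a_3,a_4)=N(a_1+a_2,a_3+a_4)\,\E\bigl[Z_{a_1}(G)Z_{a_3}(\bar G)\bigr].
\]
If $a_1+a_2$ and $a_3+a_4$ tend to infinity, then by~\eqref{eq:conc} the expectation factorises asymptotically. Hence
\[
r(a_1,a_2,a_3,a_4)\sim r(a_1,a_2,a_3+a_4)\,r(a_1+a_2,a_3,a_4).
\]
Write $c=c_1+c_2$ with $c_1$ even and $c_1,c_2\ge n/7$. Applying the last relation to the two orders $(a,b,c_1,c_2)$ and $(a,c_1,b,c_2)$ gives
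\[
r(a,b,c)\,r(a+b,c_1,c_2)\sim r(a,c_1,b+c_2)\,r(a+c_1,b,c_2).
\]
Every factor except the first has two arguments that are at least $n/7$, and so tends to $1$. Thus $r(a,b,c)\to1$, and Theorem~\ref{thm:main} is proved.\qed

\medskip\noindent
\emph{Step 3: proof of Corollary~\ref{cor:sprinkle}.}
The law of $G_1\cup G_2$ has density $Y_{d_1}$ with respect to $G(n,d)$, so the distance is $\frac12\E|Y_{d_1}-1|$. It is $O(d^{-3/2})$ by~\eqref{eq:conc}. If $D\to\infty$, then $(Y_{d_1}-1)/\sigma$ is bounded in $L^2$ and asymptotically standard normal, so the distance is asymptotic to $\sigma/\sqrt{2\pi}$. Similarly, the density of $G_1$ with respect to $G(n,d_1)$ is the normalised number of $d_2$-factors of its complement. This density is $1$ if $d=n-1$, and otherwise tends to $1$ in $L^2$ when $n-d_1\to\infty$. The pair $G_1\subseteq G_1\cup G_2$ then gives the required coupling.\qed

\begin{remark}
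Gao's conjecture also asserts normality for the numbers of Hamilton cycles and of spanning trees, which we do not treat. Corollary~\ref{cor:sprinkle} does not address the nesting conjecture when $d$ or $n-d_1$ stays bounded.
\end{remark}

\end{document}
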